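# Poles of tensor product L-functions on symplectic groups and lifts with kernels of Speh type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sigma$ be a cuspidal representation of a symplectic group. Let $\tau$ be a self-dual cuspidal representation of $\mathrm{GL}_a$, with $a$ even and trivial central character. We show that a pole of $L^S(s,\sigma\times\tau)$, coming from the largest $\tau$-summand of the Arthur parameter of $\sigma$, forces $\sigma$ to have a nonzero lift to a smaller symplectic group. The kernel of the lift is a Fourier coefficient of a representation of Speh type. We determine the first group on which the lift is nonzero, and the parameter of the lift. This extends the theorem of Kudla and Rallis on theta lifts to twists of higher degree.

## 1. Introduction

Let $F$ be a number field with adele ring $\mathbb A$, and let $W$ be a symplectic space over $F$ of dimension $w>0$. Let $\sigma$ be an irreducible cuspidal representation of $\mathrm{Sp}(W)(\mathbb A)$, and let $\tau$ be a self-dual cuspidal representation of $\mathrm{GL}_a(\mathbb A)$.

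When $a=1$, Kudla and Rallis [KR94] proved that a pole of $L^S(s,\sigma\times\tau)$ at $s=\frac{b+1}2$ forces $\sigma$ to have a nonzero theta lift to an orthogonal group in $w+1-b$ variables. See [M97], [GJS09], [Y14] for refinements. Finding the analogue for $a>1$ is the main problem of Jiang's $(\tau,b)$-theory [J14]. There the theta kernel is replaced by a Fourier coefficient of a representation attached to a Speh representation. The lift is expected to remove a summand $(\tau,b)$ from the Arthur parameter, and poles are expected to detect its nonvanishing.

Throughout, **$a$ is even and $\tau$ has trivial central character**. This includes every $\tau$ of symplectic type. Let $W'$ be a symplectic space of dimension $c\ge0$, and suppose that
$$(a-1)c+w=aB$$
for an integer $B$. A *kernel* is an irreducible representation $\Theta$ in the discrete spectrum of $\mathrm{Sp}_{aB}$, with parameter $(\tau,B)\boxplus(1,1)$. The Fourier coefficient $\mathcal F$ attached to the partition $((a-1)^c,1^w)$ takes $\varphi\in\Theta$ to an automorphic function on $\mathrm{Sp}(W')\times \mathrm{Sp}(W)$. The *lift* of $\sigma$ is spanned by the functions
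$$\theta(\varphi,\xi)(g')=\int_{[\mathrm{Sp}(W)]}\mathcal F(\varphi)(g',g)\overline{\xi(g)}\,dg,\qquad \varphi\in\Theta,\ \xi\in\sigma. \tag{1.1}$$

**Theorem.** *Let $(\tau,b)$ be a summand of the parameter $\Psi$ of $\sigma$, and assume that no summand $(\tau',b')$ has $b'>b$. Then the smallest $c$ for which some kernel gives a nonzero lift of $\sigma$ is $c=w-ab$. The lift to this group is cuspidal, and its parameter is $\Psi$ with $(\tau,b)$ removed.*

Theorem 2.1 below is more general, and covers central values too. No genericity, holomorphy or ramification condition is imposed on $\sigma$.

For globally generic representations, lifts of this kind were studied by Ginzburg [G08]. For $a=2$ and holomorphic data they are the Miyawaki liftings of Ikeda [I06] and Atobe [At20]. Ginzburg and Soudry [GS24] proposed an approach through a new Siegel–Weil formula, and took its first steps. We know of no earlier result that deduces the nonvanishing of (1.1) from a pole for arbitrary cuspidal $\sigma$. Our proof uses no Siegel–Weil formula.

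The method comes from Ginzburg and Soudry [GS20]. They use the fact that a descent shortens the Speh representation from which an Eisenstein series is induced, and they argue by induction on its length. They bound orbits by an unramified component, and compare the coefficient $((a+1)^m,(a-1)^m)$ with a constant term. We apply this to residual representations induced from a Speh representation *and $\sigma$*. A comparison of exponents shows that the induction continues up to $m=w-ab$, and yields the coefficient
$$((a+1)^m,(a-1)^m,1^w),$$
paired nontrivially with $\sigma$. Descending along the rows of length $a+1$ produces the kernel. The remaining rows give (1.1).

Several other ingredients are borrowed. Raising orbits by an $\mathrm{SL}_2$ in the stabilizer goes back to [M96], [JLS16]. The organization of root exchanges as a deformation is from [GGS17]. Our computations of constant terms follow the pattern of Rallis's tower property [R84] and Kudla's filtration [K86].

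We do not treat $\tau$ of odd degree or with nontrivial central character. The kernel that we construct may be cuspidal rather than residual, and we prove no inner product formula. We use the existence of Arthur parameters for split symplectic groups, so our results share the hypotheses of [A13]. See [AGIKMS] for their status.

**Notation**

Fix a nontrivial character $\psi$ of $F\backslash\mathbb A$, and write $[H]=H(F)\backslash H(\mathbb A)$. Automorphic representations are spaces of smooth vectors.

Let $V_p$ be the irreducible $\mathfrak{sl}_2$-module of dimension $p$, with its invariant form. An orthogonal decomposition $V=\bigoplus V_p\otimes C_p$ of a symplectic space gives an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\mathfrak g=\mathfrak{sp}(V)$, with $[h,f]=-2f$. We call the Jordan blocks of $f$ *rows*. We write $\mathfrak g_f$ for the centralizer of $f$, and $\mathfrak g^S_\mu$ for the $\mu$-eigenspace of a semisimple element $S$.

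Let $R$ be a unipotent group with Lie algebra $\mathfrak r$, and suppose that $\psi(\operatorname{tr}(f\log r))$ is a character of $R$. We denote the corresponding Fourier coefficient by $\varphi^{R,f}$, and the twisted Jacquet functor by $J_{R,f}$. To *normalize* either one is to twist it by $\delta_R^{-1/2}$, where $\delta_R=|\det \mathrm{Ad}|_{\mathfrak r}|$. If all rows are odd and $R=\exp\mathfrak g^h_{\ge2}$, we write $\mathcal F_f(\varphi)$ and $J_f$. In (1.1), $V=V_{a-1}\otimes W'\oplus W$.

We view Satake parameters as elements of the group ring of unramified characters. Put
$$u=|\cdot|^{1/2},\qquad \langle k\rangle=\frac{u^k-u^{-k}}{u-u^{-1}}\quad(k\in\mathbb Z).$$
Our assumptions on $\tau$ give, at almost all $v$,
$$\tau_v=\sum_{i=1}^{a/2}(\chi_i+\chi_i^{-1}).$$

## 2. Preliminaries and statement of the main theorem

**1. Parameters**

We use the following part of [A13, Theorem 1.5.2]. Each irreducible representation in the discrete spectrum of $\mathrm{Sp}(W)$ has a *parameter* $\Psi=\boxplus(\tau_i,b_i)$. The pairs are distinct, each $\tau_i$ is self-dual and cuspidal, and the Satake parameter at almost all $v$ is $\Psi_v=\sum\tau_{i,v}\langle b_i\rangle$. By [JS81], the families of Satake parameters of distinct cuspidal representations of general linear groups, unitary or not, are linearly independent.

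**Theorem 2.1.** *Let $\sigma$ be cuspidal, with parameter $\Psi$.*

*I. Let $w-c=ab$, $b\in\mathbb Z$, and suppose that $\theta(\varphi,\xi)\neq0$. At almost all $v$, this function is a generalized Hecke eigenfunction with Satake parameter $\Psi_v-\tau_v\langle b\rangle$. If $b\geq1$, then $\Psi$ has a summand $(\tau,b')$ with $b'\ge b$.*

*II. Let $b\ge0$. Assume that $\Psi$ has no summand $(\tau,b')$ with $b'>b$, and that*
$$L^S(s,\sigma\times\tau)L^S(2s,\tau,\wedge^2)\quad\text{has a pole at}\quad s_0=\tfrac{b+1}2. \tag{2.1}$$
*Then some kernel gives a nonzero lift of $\sigma$ with $c=w-ab$, and no kernel does so for smaller $c$.*

*III. Assume, in addition, that $b'\le b+1$ for all summands $(\tau',b')$ of $\Psi$. Then every lift with $c=w-ab$ is cuspidal.*

Here $S$ is any finite set of places containing the Archimedean and the ramified ones. For $b\ge1$, (2.1) says that $L^S(s,\sigma\times\tau)$ has a pole at $s_0$. For $b=0$, it says that $\tau$ is symplectic and $L^S(\frac12,\sigma\times\tau)\ne0$.

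We have
$$L^S(s,\sigma\times\tau)=\prod_{(\tau',b')}\ \prod_{x=-(b'-1)/2}^{(b'-1)/2}L^S(s+x,\tau\times\tau'). \tag{2.2}$$
Each $L^S(z,\tau\times\tau')$ is nonzero for real $z\ge1$. It is holomorphic except for a simple pole at $z=1$ when $\tau'=\tau$. Hence the theorem of the introduction follows from Theorem 2.1. Iterating it gives:

**Corollary 2.2.** *Let $\Psi=(1,1)\boxplus(\tau_1,b_1)\boxplus\cdots\boxplus(\tau_l,b_l)$, where all $\tau_i$ have even degree and trivial central character. Then $\sigma$ is joined to the trivial group by a chain of $l$ nonzero cuspidal lifts, each removing one summand.*

We will need to read off cuspidal data from Hecke eigenvalues.

**Lemma 2.3.** *Let $\phi$ be a smooth automorphic function of uniform moderate growth on a symplectic group. Assume that it is a generalized Hecke eigenfunction, with Satake parameter $t_v$, at almost all $v$. Consider its normalized constant term along the parabolic subgroup with Levi factor $\mathrm{GL}_j\times\mathrm{Sp}$, $j\geq 0$. Suppose that a character of absolute value $|z|^\gamma$ occurs in the action of the center of $\mathrm{GL}_j(F_v)$ on it.*

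*Then there are unitary cuspidal representations $\rho_i$ of $\mathrm{GL}_{n_i}$, real numbers $e_i$, and a parameter $\Psi_0$, such that, at almost all places,*
$$t_v=\Psi_{0,v}+\sum_i\big(\rho_{i,v}|\cdot|^{e_i}+\rho_{i,v}^\vee|\cdot|^{-e_i}\big).$$
*Moreover, $\sum_{i\le l}n_i=j$ and $\sum_{i\le l}n_ie_i=\gamma$ for some $l$.*

*Proof.* The spherical Hecke algebra of a Levi subgroup $M$ is finite over that of the group. So each constant term is finite under $Z_M(F_v)$. Take the generalized eigencomponent in question. Some further constant term of it, along a parabolic subgroup with Levi factor $M$, has a nonzero cuspidal component [MW95, I.3.7]. Since $Z_M(F)Z_M(F_v)$ is cocompact in $Z_M(\mathbb A)$, translations and a Fourier expansion produce a nonzero such component with a central character. Pair it with an irreducible cuspidal representation of $M$ and compare Hecke eigenvalues. ∎

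**2. Exchanging roots**

**Lemma 2.4.** *Let $R_1,R_2$ be unipotent groups on which $f$ defines characters. Assume that $R_0=R_1\cap R_2$ contains all commutators $[R_i,R_j]$, and that $\operatorname{tr}(f[\cdot,\cdot])$ pairs $\mathfrak r_1/\mathfrak r_0$ and $\mathfrak r_2/\mathfrak r_0$ perfectly. Let $H$ normalize both groups and fix their characters.*

*Let $\varphi$ run over a discrete representation, or over its image under a constant term map. Then the restrictions to $H(\mathbb A)$ of the normalized coefficients $\varphi^{R_i,f}$ form the same space for $i=1,2$. Over a $p$-adic field, the normalized modules $J_{R_i,f}$ are isomorphic as representations of $H$.*

*Proof.* This is [GRS11, Lemma 7.1] and its local form [GGS17], with the action of $H$ recorded. Choose complements $\mathfrak y,\mathfrak x$ to $\mathfrak r_0$ in $\mathfrak r_1,\mathfrak r_2$, killed by $f$. Expand $\varphi^{R_0,f}$ along $R_2$ and unfold the integral over $R_1$. For a Schwartz function $\alpha$ on $\mathfrak x(\mathbb A)$ and $g\in H(\mathbb A)$, this gives
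$$\delta_{R_1}^{-1/2}(g)\int\alpha(x)\varphi^{R_1,f}(ge^x)\,dx=\delta_{R_2}^{-1/2}(g)\int\hat\alpha(y)\varphi^{R_2,f}(ge^y)\,dy .$$
The change of variable in $y$ contributes the modulus of $g$ on $\mathfrak r_1/\mathfrak r_0$, which equals $(\delta_{R_1}/\delta_{R_2})^{1/2}(g)$. By the Dixmier–Malliavin theorem, every vector is a finite sum of vectors smoothed along $R_2(\mathbb A)$. This gives one inclusion, and the other is symmetric. Locally, the same integral gives the isomorphism. ∎

We apply this in a fixed pattern. Let $V=L\oplus V^0\oplus L^*$, where $L,L^*$ are dual isotropic $\mathfrak{sl}_2$-submodules and $V^0$ has odd rows. Assume that all rows of $L$ have the same length. Let $Z$ act on the three summands by $1,0,-1$, and put
$$R_t=\exp\mathfrak g^{h+tZ}_{>1},\qquad t>0.$$

The group $R_t$ changes only at finitely many values of $t$, called *walls*. At a wall, the part of $\mathfrak g_1^{h+tZ}$ with $Z<0$ leaves, and the part with $Z>0$ enters. The entering part is the direct sum of its intersection $\mathfrak k_t$ with $\mathfrak g_f$ and its intersection with $[e,\mathfrak g]$. The latter pairs perfectly with the leaving part. Adjoining it to $R_t$ gives a group $R_t^\flat$. Thus a wall is crossed in two steps:
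$$\text{exchange }R_{t-}\text{ for }R_t^\flat,\quad\text{then expand along }\mathfrak k_t,\qquad R_{t+}=R_t^\flat\exp\mathfrak k_t. \tag{2.3}$$
The exchange is equivariant for the subgroup of the centralizer of $(e,h,f)$ that preserves $L$.

The spaces $\mathfrak k_t$ exhaust $\mathfrak g_f^{Z>0}$. For large $t$, the coefficient along $R_t=R_\infty$ is the constant term with Levi factor $\mathrm{GL}(L)\times\mathrm{Sp}(V^0)$, followed by the coefficients attached to $f|_L$ and $f|_{V^0}$.

**3. A vanishing criterion**

Over a $p$-adic field $k$, consider
$$\Pi=\operatorname{Ind}\big(\chi_1\circ\det{}_{B_1}\times\cdots\times\chi_{a/2}\circ\det{}_{B_{a/2}}\rtimes\Sigma\big). \tag{2.4}$$
Here the $\chi_i$ are unramified, $B_i\geq0$, and $\Sigma$ is an unramified principal series of $\mathrm{Sp}_{c_0}$, $c_0\ge0$. So $\Pi$ is induced from a character of a parabolic subgroup $P$.

Let $\mathcal C=\mathrm{Ad}(\mathrm{Sp}(V))\mathfrak n_P$, a closed cone. Every $y\in\mathcal C$ satisfies
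$$\operatorname{rank}y^a\le c_0. \tag{2.5}$$
Indeed, if $X$ is the isotropic space belonging to the first $a/2$ blocks, then $y^{a/2}V\subset X^\perp$ and $y^{a/2}X=0$.

Make $V$ a $k[T]$-module through $f$. Call a module endomorphism *free* if it factors through a direct sum of copies of $k[T]/(T^a)$.

**Lemma 2.5.** *Let $S$ be semisimple with rational eigenvalues, let $f\in\mathfrak g^S_{-2}$, and let $0\le\mu<2$. Let $R\supset\exp\mathfrak g^S_{>\mu}$ be unipotent. Let $\lambda$ be a linear form on $\mathfrak r$ that defines a character of $R$ and agrees with $\operatorname{tr}(f\cdot)$ on $\mathfrak g^S_{>\mu}$. Suppose that the corresponding twisted Jacquet module of $\Pi$ is nonzero. Then:*

1. *$f\in\mathcal C$.*
2. *If $\operatorname{rank}f^a=c_0$, then $\lambda(\kappa)=0$ for every free $\kappa\in\mathfrak r\cap\mathfrak g^S_\mu$.*

*Proof.* By the localization principle [BZ76, §6], $\lambda$ vanishes on $\mathfrak r\cap\mathrm{Ad}(g)\mathfrak p$ for some $g$. So $\lambda=\operatorname{tr}(y\cdot)$ for some $y\in\mathcal C$. Write $y=f+y_{-\mu}+(\text{terms of higher weight})$. Conjugating by the torus generated by $S$ and rescaling, we obtain elements
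$$y(\epsilon)=f+\epsilon y_{-\mu}+o(\epsilon)\in\mathcal C$$
along a sequence $\epsilon\to0$. This proves (1).

In (2), we have $\operatorname{rank}y(\epsilon)^a\le\operatorname{rank}f^a$ by (2.5). Hence $A=\sum_{i+j=a-1}f^iy_{-\mu}f^j$ maps $\ker f^a$ into $\operatorname{im}f^a$. It follows that $\operatorname{tr}(AA')=0$ whenever $f^aA'=A'f^a=0$.

Write $\kappa=\beta\alpha$, through a free $k[T]/(T^a)$-module. On each summand of that module, let $A_0$ send $T^{a-1}$ to $1$ and the other monomials to $0$. Then $\sum_{i+j=a-1}T^jA_0T^i=1$. Taking $A'=\beta A_0\alpha$, we get
$$0=\operatorname{tr}(AA')=\operatorname{tr}(y_{-\mu}\kappa)=\lambda(\kappa).\qquad∎$$

A nonzero global coefficient gives a nonzero twisted Jacquet module at each finite place. So the lemma also applies to automorphic representations with one local component that is a subquotient of (2.4).

**4. Constant terms of the coefficients**

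Let $V=V_p\otimes C\oplus V_q\otimes D$, in one of two cases:

- (α) $\{p,q\}=\{1,a-1\}$ and $c_0=0$;
- (β) $p=1$, $q=a+1$ and $\dim D=c_0$.

In both, $\operatorname{rank}f^a=c_0$. Let $C=X\oplus C^0\oplus X^*$, with $X$ isotropic of dimension $j$. Let $N_X$ be the unipotent radical of the stabilizer of $X$ in $\mathrm{Sp}(C)$. Put $L=V_p\otimes X$ and
$$\gamma=\tfrac j2\big((p-1)(\dim C-j)+\dim D\big). \tag{2.6}$$

**Lemma 2.6.** *Let $\varphi$ lie in a discrete representation with a component that is a subquotient of (2.4). The normalized constant term of $\mathcal F_f(\varphi)$ along $N_X$ is a sum of terms indexed by $x\in\operatorname{Hom}(X,D)(F)$, with these properties.*

1. *The term $x=0$ is a normalized coefficient along $R_\infty$, twisted by a character of $\mathrm{GL}(X)$ that equals $|z|^\gamma$ on scalars.*
2. *In case (β) there are no other terms.*
3. *In case (α), a term $x\ne0$ vanishes unless $Y=x(X)$ is isotropic. It is then left invariant under $N_Y(\mathbb A)\subset\mathrm{Sp}(D)(\mathbb A)$.*

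*Locally, the normalized module $J_f(\Pi)_{N_X}$ is the space of compactly supported sections of an equivariant sheaf on $\operatorname{Hom}(X,D)$, whose fibers have the same properties.*

*Proof.* We cross the walls by (2.3). The space $\mathfrak g_f^{Z>0}$ has three parts:

- $\mathfrak n_X$;
- maps among the rows of length $p$ that are divisible by $T$, which occur only if $p=a-1>1$;
- a copy of $\operatorname{Hom}(D,X)$, whose wall is $t=p+q-1$.

Multiplication by $T$ on $k[T]/(T^{a-1})$ factors through $k[T]/(T^a)$, so the second part is free. In case (β) the third part is free too, since maps between rows of lengths $1$ and $a+1$ factor through a row of length $a$.

By Lemma 2.5, only the trivial character occurs along free directions. Along $\mathfrak n_X$ we take the trivial character by definition. This leaves the expansion in $x$, and proves (2).

For $x=0$ we continue to $R_\infty$. Each $\mathfrak k_t$ changes the normalization by the square root of its modulus. Outside $\mathfrak n_X$, the directions are:

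- a space of dimension $\frac{p-1}2j^2$, of $Z$-weight $2$;
- a space of dimension $(p-1)j\dim C^0+j\dim D$, of $Z$-weight $1$.

Half of the total weight is (2.6). This proves (1).

In case (α) there is no wall in $(a-1,a]$. So the term indexed by $x$ is the coefficient along $\exp\mathfrak g^S_{\geq2}$, $S=h+aZ$, attached to $f+f_x\in\mathfrak g^S_{-2}$. Here $f_x$ maps the bottom of $L$ to the top of $V_q\otimes D$ by $x$. It maps the bottom of $V_q\otimes D$ to the top of $L^*$ by the adjoint of $x$.

If $Y$ is not isotropic, then $(f+f_x)^{2p+q-1}\ne0$. Since $2p+q-1\ge a$, the term vanishes by Lemma 2.5(1) and (2.5).

If $Y$ is isotropic, the rows of $V_q\otimes Y$ join rows of $L$ to form rows of length $a$ for $f+f_x$, and similarly on the dual side. Elements of $\mathfrak n_Y$ commute with $f+f_x$. They are sums of maps into or out of these rows, so they are free. Apply Lemma 2.5(2), with $\mu=0$, first to the center of $N_Y$ and then to $N_Y$. This gives (3). The local proof is the same, with fibers in place of Fourier coefficients. ∎

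## 3. The unramified correspondence

Let $M$ be a smooth representation of a product of $p$-adic symplectic groups. Its *exponents* are the support, in the torus of unramified characters, of the unramified part of its normalized Jacquet module along a Borel subgroup.

Suppose that the exponents lie in a closed set stable under the Weyl group. Then each Hecke operator whose Satake transform vanishes on that set acts locally nilpotently on spherical vectors, since these inject into the Jacquet module. For $\nu=(\nu_1,\nu_2,\dots)$, put $[\nu]=\sum(\nu_i+\nu_i^{-1})$.

**Proposition 3.1.** *Let $\Pi$ be as in (2.4).*

1. *Let $c_0=0$ and $V=V_{a-1}\otimes W'\oplus W$. The exponents $(\nu',\nu)$ of $J_f(\Pi)$ on $\mathrm{Sp}(W')\times\mathrm{Sp}(W)$ satisfy*
$$[\nu]-[\nu']=\sum_i(\chi_i+\chi_i^{-1})\langle B_i-c\rangle.$$
2. *Let $V=V_{a+1}\otimes W''\oplus V'$, with $\dim W''=c_0$. The exponents of $J_f(\Pi)$ on $\mathrm{Sp}(V')$ satisfy*
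$$[\nu]=\sum_i(\chi_i+\chi_i^{-1})\langle B_i-c_0\rangle.$$

*Proof.* We use the geometric lemma [BZ77]. A Jacquet module of $\Pi$ along $\mathrm{GL}_l\times\mathrm{Sp}$ has a filtration whose pieces move parts of each block, and of $\Sigma$, into $\mathrm{GL}_l$. The $\mathrm{GL}_l$ factor is generic only if at most one character is taken from each end of each block. The two ends of a block $(\chi,B)$ contribute $\chi u^{1-B}$ and $\chi^{-1}u^{1-B}$. Taking the first leaves the block $(\chi u,B-1)$. Taking the second is the same operation with $\chi$ inverted. Taking both leaves $(\chi,B-2)$.

We also use the identities
$$\langle k\rangle=u^{1-k}+u\langle k-1\rangle=u\langle k+1\rangle-u^{k+1}. \tag{3.1}$$

(1) We argue by induction on $\dim V$, the case $V=0$ being trivial. Note that
$$\sum(B_i-1)=\tfrac12\big((a-1)c+w-a\big). \tag{3.2}$$

Suppose first that $w>0$. Apply Lemma 2.6 to a line $X\subset W$, so that $p=1$, $D=W'$ and $\gamma=c/2$.

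In the fiber at $x=0$, one end of one block $(\chi,B)$ is removed. Thus $\nu_1=\chi u^{1-(B-c)}$. The claim for this fiber follows by induction from the first identity in (3.1).

The nonzero $x$ form one orbit under $\mathrm{Sp}(W')$. Its stabilizer in $\mathrm{GL}(X)\times\mathrm{Sp}(W')$ is $(\mathrm{GL}_1^\Delta\times\mathrm{Sp}_{c-2})N_Y$, and $N_Y$ acts trivially on the fiber.

The element $f+f_x$ has a row $L'=X\oplus V_{a-1}\otimes Y$ of length $a$, and its dual. Moreover $S=h'+Z'$, where $h'$ is a neutral element for $f+f_x$, and $Z'$ is attached to $L'$. Run (2.3) for these data from $t=1$ to $\infty$. All of $\mathfrak g_{f+f_x}^{Z'>0}$ is crossed, and all of it is free. Half of its total weight is
$$\tfrac a2+\tfrac12(a-1)(c-2)+\tfrac12(w-2).$$
This equals (3.2).

At the end we take a Whittaker module on $\mathrm{GL}(L')=\mathrm{GL}_a$. So both ends of every block are removed, and the center acts by $|z|^{-\sum(B_i-1)}$. The two contributions cancel. There remains the factor $|z|^{c/2}$ from the directions $\operatorname{Hom}(W',X)$. This is the square root of the modulus character of the stabilizer of $Y$ in $\mathrm{Sp}(W')$.

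The sections over $x\neq0$ therefore form a module obtained by normalized induction from that stabilizer. The inducing module is $C_c^\infty(k^\times)\otimes J'$, where $\mathrm{GL}(X)\times\mathrm{GL}(Y)$ acts by translations on the first factor. The module $J'$ is the one in (1), with $c,w,B_i$ all lowered by $2$. So $\nu_1^{\pm1}$ is a coordinate of $\nu'$, the numbers $B_i-c$ are unchanged, and induction applies.

Now let $w=0$ and $c>0$. Apply Lemma 2.6 to a line $X\subset W'$. Then $p=a-1$, $\gamma=\frac12(a-2)(c-1)$, and only $x=0$ occurs. We take a Whittaker module on $\mathrm{GL}_{a-1}$. So one block $(\chi,B)$ loses one end, and all the others lose both. By (3.2),
$$\nu'_1=\chi\,|\cdot|^{\frac{B-1}2-\sum(B_i-1)+\gamma}=\chi u^{B-c+1}.$$
Since $c$ drops by $2$, the claim follows by induction from the second identity in (3.1).

(2) Use case (β) of Lemma 2.6 with a line in $V'$. A piece in which $\Sigma$ loses a character contributes nothing, by (2.5) and Lemma 2.5(1). The other pieces give $\nu_1=\chi u^{1-(B-c_0)}$. By (3.1), induction reduces us to $V'=0$.

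In that case $\sum(B_i-c_0)=0$. Permuting the blocks does not change the composition factors of $\Pi$, so any block may be placed first. If $J_f(\Pi)\ne0$, then $f\in\mathcal C$, and hence $B_i\le\dim\ker f=c_0$ for each $i$. Thus all $B_i$ equal $c_0$, as required. ∎

## 4. The coefficient $((a+1)^c,(a-1)^c,1^w)$ of a residual representation

In this section we assume the hypotheses of Theorem 2.1(II).

By (2.2), exactly one factor of (2.1) has a pole at $s_0$, and this pole is simple. If $b\ge1$, it comes from a summand $(\tau,b)$ of $\Psi$. All the other factors must be nonzero at $s_0$. At $s_0+l$, $l\ge1$, each factor of (2.2) either takes one of these nonzero values or has argument greater than $1$. Hence
$$L^S(s_0+l,\sigma\times\tau)\ne0,\infty\qquad(l=1,2,\dots). \tag{4.1}$$

Put $c=w-ab$. This is a nonnegative even integer, and we assume here that $c>0$. Let $G_k=\mathrm{Sp}_{w+2ak}$, and put $\lambda^0_i=s_0+c-i$ for $1\le i\le c$.

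**Proposition 4.1.** *There is an irreducible discrete representation $\mathcal E$ of $G_c$ with cuspidal support $\tau^{\otimes c}\otimes\sigma$ and the single cuspidal exponent $-\lambda^0$. At almost all $v$, $\mathcal E_v$ is a subquotient of (2.4), with the $\chi_i$ given by $\tau_v$, with all $B_i=b+2c$, and with $c_0=c$.*

*Proof.* Consider the Eisenstein series $E(\phi,\lambda)$ induced from $\tau|\det|^{\lambda_1}\otimes\cdots\otimes\tau|\det|^{\lambda_c}\otimes\sigma$. Its intertwining operators are products of operators of rank one.

Those attached to $\lambda_i\pm\lambda_j$ are holomorphic at $\lambda^0$, except for simple poles along $\lambda_i-\lambda_{i+1}=1$ [MW89].

The operator for $\tau|\det|^s\otimes\sigma$ has at most simple poles for $s>0$, and its residues give discrete representations [MW95, IV.3.11]. Suppose that it had a pole at $s=s_0+l$, $l\ge1$. Then $\Psi_v+\tau_v(u^{2s}+u^{-2s})$ would be the Satake parameter attached to an Arthur parameter. This forces $(\tau,2s-1)$ to be a summand of $\Psi$, contrary to our assumption.

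Put
$$p(\lambda)=(\lambda_c-s_0)\prod_{i<c}(\lambda_i-\lambda_{i+1}-1).$$
Then $p(\lambda)E(\phi,\lambda)$ is holomorphic at $\lambda^0$. Only the Weyl element that inverts all simple roots contributes to its constant term there.

The operator for that element is a product of local operators at $S$ and the factor
$$\prod_{i<j,\ \pm}\frac{L^S(\lambda_i\pm\lambda_j,\tau\times\tau)}{L^S(1+\lambda_i\pm\lambda_j,\tau\times\tau)}\ \prod_i\frac{L^S(\lambda_i,\sigma\times\tau)\,L^S(2\lambda_i,\tau,\wedge^2)}{L^S(1+\lambda_i,\sigma\times\tau)\,L^S(1+2\lambda_i,\tau,\wedge^2)} .$$
By (2.1) and (4.1), $p(\lambda)$ times this factor is holomorphic and nonzero at $\lambda^0$. The local operators can be made nonzero by using sections supported in the open cell.

So the residue is nonzero, and its only cuspidal exponent is $-\lambda^0$. It is square integrable by Langlands's criterion. Let $\mathcal E$ be an irreducible summand of the representation that it generates. Its Satake parameter is
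$$(\Psi_v-\tau_v\langle b\rangle)+\tau_v\langle b+2c\rangle .$$
The first term is a Satake parameter for $\mathrm{Sp}_c$, and the last assertion follows. ∎

For even $k\le c$, let $\mathcal E_k$ be the space of restrictions to $G_k$ of the constant terms of $\mathcal E$ with Levi factor $\mathrm{GL}_{2a}^{(c-k)/2}\times G_k$. Thus $\mathcal E_c=\mathcal E$ and $\mathcal E_0=\sigma$.

By [MW89], the normalized constant terms of $\mathcal E_{k+2}$ along $\mathrm{GL}_{2a}\times G_k$ form, on $K$-finite vectors, the space
$$\Delta(\tau,2)|\det|^{-(s_0+k+\frac12)}\otimes\mathcal E_k. \tag{4.2}$$
Here $\Delta(\tau,2)$ is the Speh representation. It has a nonzero coefficient attached to $(a^2)$ [JL13].

Let $f_k$ be the nilpotent element of type $((a+1)^k,(a-1)^k,1^w)$ in the Lie algebra of $G_k$. Fix $0\ne\xi\in\sigma$.

**Proposition 4.2.** *For $k=0,2,\dots,c$ there is $\varphi\in\mathcal E_k$ such that*
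$$\int_{[\mathrm{Sp}(W)]}\mathcal F_{f_k}(\varphi)(g)\overline{\xi(g)}\,dg\ne0. \tag{4.3}$$

*Proof.* This is clear for $k=0$. Assume it for some $k<c$, and suppose that it fails for $k+2$.

Write the space of $G_{k+2}$ as $V_a\otimes F^2\otimes F^2\oplus V^0$, where $V^0$ is the space of $G_k$. Let $f$ act through $V_a$ on the first summand, and as $f_k$ on $V^0$. The two factors $F^2$ give two copies of $\mathrm{SL}_2$ commuting with the triple of $f$. Denote their coroots by $Z,Z'$. Let $TN$ be the Borel subgroup of the first copy.

We use (2.3) for $Z$, so that $L$ has two rows of length $a$. For each group $R$ that occurs, let $\Lambda_R(\varphi)$ be the normalized coefficient $\varphi^{R,f}$, integrated against $\bar\xi$ over $[\mathrm{Sp}(W)]$.

*Step 1.* Let
$$R'=\exp\big(\mathfrak g^h_{\ge2}+(\mathfrak g^h_1)^{Z'=1}\big).$$
The first $\mathrm{SL}_2$ normalizes $R'$ and fixes its character. So $\Lambda_{R'}(\varphi)$ is an automorphic function on this $\mathrm{SL}_2$. For small $t$ we have $R_t=\exp(\mathfrak g^h_{\ge2}+(\mathfrak g^h_1)^{Z=1})$. Lemma 2.4 exchanges $R'$ for this group, and then for $R^\flat_{1/2}$, equivariantly under $TN\times\mathrm{Sp}(W)$.

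At the first wall, $t=\frac12$, the space $\mathfrak k_t$ is the Lie algebra of $N$. A nontrivial character of $N$ gives the coefficient along $\exp\mathfrak g^{h+Z}_{\ge2}$ attached to $f+f'$, where $f'\neq0$ is a lowering element of the first $\mathfrak{sl}_2$. Since $V_a\otimes F^2=V_{a+1}\oplus V_{a-1}$, this is the coefficient $\mathcal F_{f_{k+2}}$, up to a rational conjugation fixing $W$.

By our supposition, $\Lambda_{R'}(\varphi)$ has no nontrivial Fourier coefficient along $N$, for any $\varphi$. It is then left invariant under $N(\mathbb A)$ and $\mathrm{SL}_2(F)$, and hence constant. In particular, for small $t$, all the functions $\Lambda_{R_t}(\varphi)$ are constant on $T(\mathbb A)$.

*Step 2.* We follow the action of $T$ across the walls. An exchange preserves the property that all normalized coefficients transform under $T(\mathbb A)$ by a given character.

Integration over $[\mathfrak k_t]$ preserves the corresponding property of unnormalized coefficients. To see this, fix a finite place $v$, and average the right translates of $\varphi$ over larger and larger compact open subgroups of $\mathfrak k_t(F_v)$. For each $g\in T(\mathbb A)\mathrm{Sp}(W)(\mathbb A)$, the coefficients of these averages at $g$ tend to the integral over $[\mathfrak k_t]$, by Fourier expansion. They are bounded by a fixed function of moderate growth, so the limit passes through the pairing with $\xi$.

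Hence $T$ acts on $\Lambda_{R_\infty}$ by $|z|^{-\eta}$, where $\eta$ is half of the total $Z$-weight of $\mathfrak g_f^{Z>0}$. The part of weight $2$ has dimension $2a$. A row of length $p$ in $V^0$ contributes $2\min(a,p)$ dimensions of weight $1$. Therefore
$$\eta=2a+ka+k(a-1)+w=a(2k+2)+w-k.$$

*Step 3.* By (4.2) and the induction hypothesis, $\Lambda_{R_\infty}$ is not identically zero. The torus $T$ is the center of $\mathrm{GL}(L)$. By (4.2), it acts by $|z|^{-\eta'}$, where
$$\eta'=a(2s_0+2k+1)=a(2k+2)+ab.$$
The equality $\eta=\eta'$ gives $k=w-ab=c$. This contradicts $k<c$. ∎

## 5. Proof of Theorem 2.1

**I.** At almost all $v$, the component $\Theta_v$ is a subquotient of (2.4), with $c_0=0$ and all $B_i=B=b+c$. The map $\varphi\mapsto\mathcal F(\varphi)$ factors through $J_f(\Theta_v)$, and $\xi$ is a Hecke eigenfunction with parameter $\Psi_v$.

By Proposition 3.1(1), $\theta(\varphi,\xi)$ is a generalized eigenfunction with parameter $\Psi_v-\tau_v\langle b\rangle$. By Lemma 2.3, with $j=0$, this is the Satake parameter of a sum of cuspidal representations with nonnegative multiplicities. If $b\geq1$, then $\tau|\det|^{(b-1)/2}$ must therefore occur in $\Psi$. So $\Psi$ has a summand $(\tau,b')$ with $b'\ge b$.

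**II.** There is no nonzero lift for $c<w-ab$, by Part I. If $w=ab$, then $\Psi=(\tau,b)\boxplus(1,1)$, and we take $\Theta=\sigma$. Assume now that $c=w-ab>0$, and put $B=b+c$. Write the space of $G_c$ as
$$V_{a+1}\otimes W''\oplus V',\qquad V'=V_{a-1}\otimes W'\oplus W,$$
where $\dim W''=c$ and $\dim V'=aB$. Accordingly, write $f_c=f^{(1)}+f^{(2)}$ and $h=h_1+h_2$.

*Step 1. The coefficient $\mathcal F_{f_c}$ is a composition.* We claim that the functions $\mathcal F_{f_c}(\varphi)$ and $\mathcal F_{f^{(2)}}(\mathcal F_{f^{(1)}}(\varphi))$ form the same space on $\mathrm{Sp}(W)$. This is a form of [GRS03, Lemma 6] that keeps track of $\mathrm{Sp}(W)$.

The two unipotent groups differ only in the mixed part $\mathfrak m\cong V_{a+1}\otimes W''\otimes V'$ of $\mathfrak g$. Its $(h_1,h_2)$-weights $(i,j)$ are even, with $|i|\le a$ and $|j|\le a-2$. Keep the two diagonal parts fixed, and adjoin the weight spaces of $\mathfrak m$ with $i+tj>1$. For $t=0$ and $t=1$ we get the two groups in question.

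Let $0<t<1$, and take two elements of $\mathfrak m$ with $i+tj\ge1$. Their bracket has a component in $\mathfrak{sp}(V')$ of $h_2$-weight at least $2/t>2$, and $f^{(2)}$ kills it. Its other component has $h_1$-weight at least $2$, with equality only if both elements have $i+tj=1$ and opposite values of $j$. So $f_c$ defines a character on each of these groups.

At a wall, the weight space $(i,j)$ with $j>0$ enters, and the weight space $(2-i,-j)$ leaves. They are paired by $f^{(1)}$. Since $2-a\le i\le0$, the element $f^{(1)}$ maps the weight space $2-i$ of $V_{a+1}$ isomorphically onto the weight space $-i$. So the pairing is perfect, and Lemma 2.4 proves the claim.

Let $\mathcal I$ be the space of restrictions to $\mathrm{Sp}(V')$ of the functions $\mathcal F_{f^{(1)}}(\varphi)$, $\varphi\in\mathcal E$. By Proposition 4.2, the functional
$$\ell(\phi)=\int_{[\mathrm{Sp}(W)]}\mathcal F_{f^{(2)}}(\phi)(g)\overline{\xi(g)}\,dg$$
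is nonzero on $\mathcal I$.

*Step 2. The functions in $\mathcal I$ are square integrable.* Apply case (β) of Lemma 2.6. The normalized constant term of an element of $\mathcal I$ along $\mathrm{GL}_j$ is a coefficient of a constant term of $\mathcal E$, twisted by $|\det|^{c/2}$. By Proposition 4.1, it vanishes unless $j=ai$ with $i\le c$. In that case the center acts with exponent
$$a\sum_{l=1}^i\Big(\frac c2-(s_0+c-l)\Big)=-\frac{ai(B-i)}2 .$$
This is negative, because $j\le aB/2$.

Langlands's criterion [MW95, I.4.11] now applies. Its proof needs only uniform moderate growth and the fact that the constant terms are eigenfunctions of the centers. Indeed, on a Siegel set a function differs from an alternating sum of its proper constant terms by a rapidly decreasing function [MW95, I.2.12]. Induction on the rank then bounds it by the square root of the modulus character of the Borel subgroup times a strictly negative exponential.

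The space $\mathcal I$ is stable under derivatives, so it consists of smooth vectors of $L^2([\mathrm{Sp}(V')])$.

*Step 3. The kernel.* Choose $\phi\in\mathcal I$ with $\ell(\phi)\ne0$. By Propositions 4.1 and 3.1(2), at almost all $v$ it is a generalized Hecke eigenfunction with Satake parameter
$$1+\tau_v\langle b+2c-c\rangle=1+\tau_v\langle B\rangle.$$
As it lies in a unitary representation, it is an eigenfunction.

A Hecke eigenfunction in $L^2$ lies in the discrete spectrum. This is because, in each continuous family of Eisenstein series, a given Satake parameter at $v$ occurs on a set of measure zero. So $\phi$ is a sum of vectors in irreducible discrete representations with parameter $(\tau,B)\boxplus(1,1)$.

This sum converges in the topology of smooth vectors. The functional $\ell$ is continuous in that topology, since $\xi$ is rapidly decreasing. Hence $\ell$ is nonzero on one of these representations, $\Theta$. For $\varphi\in\Theta$ we have $\ell(\varphi)=\theta(\varphi,\xi)(1)$. This proves Part II.

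**III.** Let $\Theta$ be any kernel, with $c=w-ab$ and $B=b+c$. Suppose that $\theta(\varphi,\xi)$ has a nonzero constant term along $N_X$, where $X\subset W'$ is isotropic of dimension $j\ge1$.

Apply case (α) of Lemma 2.6, with $p=a-1$, $C=W'$ and $D=W$. Group the terms $x\ne0$ according to $Y=x(X)$. The sum of the terms with a given $Y$ is invariant under the rational stabilizer of $Y$ and under $N_Y(\mathbb A)$. Unfolding the integral against $\bar\xi$ produces the constant term of $\xi$ along $N_Y$, which is zero. So only $x=0$ contributes.

That term is a coefficient of the constant term of $\Theta$ along $\mathrm{GL}_{j(a-1)}$. Apply Lemma 2.3 to $\Theta$. The trivial character occurs only once in its parameter, so all the $\rho_i$ equal $\tau$. Thus $j(a-1)=ak$ for an integer $k$, and the $e_i$ are distinct elements of $\{\frac{B-1}2,\dots,\frac{1-B}2\}$. Every central exponent of this constant term is therefore at least $-ak(B-k)/2$.

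Add (2.6). Every central exponent of the constant term of $\theta(\varphi,\xi)$ is then at least
$$-\frac{ak(B-k)}2+\frac j2\big((a-2)(c-j)+w\big)=\frac j2\Big(b+\frac ja\Big).$$

On the other hand, the Satake parameters of $\theta(\varphi,\xi)$ are $\Psi_v-\tau_v\langle b\rangle$, by Part I. By hypothesis, each $\tau'|\det|^x$ occurring here has $|x|\le b/2$. By Lemma 2.3, the same central exponents are at most $jb/2$. This is a contradiction, so $\theta(\varphi,\xi)$ is cuspidal. By Part I, its irreducible components have parameter $\Psi$ with $(\tau,b)$ removed, or $\Psi$ itself if $b=0$. ∎
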